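\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\wCat}{\omega\mathbf{Cat}}
\newcommand{\bicats}{\mathbf{Bicat}_s}
\DeclareMathOperator{\Alg}{Alg}
\DeclareMathOperator{\Seg}{Seg}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Path}{Path}
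\DeclareMathOperator{\fib}{fib}

\begin{document}

\title{Patterns of semi-strictness}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine, for every $n\le\omega$, which compositions and interchange laws of a weak $n$-category can be made strict at the same time. Choose some directions of composition to be strictly associative and unital, and some pairs of directions to satisfy strict interchange. The Eckmann--Hilton argument rules out any choice in which two strict directions below the top one interchange strictly. We prove that there is no other obstruction. For each remaining choice we construct a contractible globular operad satisfying the chosen laws, and show that every weak $n$-category in the sense of Rezk is equivalent to one of its algebras. There are therefore exactly $2^{n-1}-1$ maximal patterns of semi-strictness in finite dimension $n\ge2$.
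\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section*{Introduction}
\addcontentsline{toc}{section}{Introduction}

A tricategory can be weak in its horizontal composition, in its vertical composition, and in the interchange between them. Some weakness has to remain, since strict 3-categories cannot produce non-trivial braidings. Gordon, Power and Street \cite{gps} proved that weak interchange is enough. Joyal and Kock \cite{jk} showed that weak horizontal units produce all braided monoidal categories, and Cheng and Corner \cite{cc1,cc2} showed the same for weak vertical composition. These results suggest that the weakness can be moved around quite freely. They lead to a general question: \emph{in dimension $n$, which compositions and interchanges can be strict simultaneously?}

Work beyond dimension 3 has concentrated on particular candidates. Simpson \cite{sim} proposed weakening only the units. Henry \cite{hen} proved a version of this for groupoids, with composition restricted to regular diagrams, and Chanavat and Hadzihasanovic \cite{ch} proved a semi-strictification of that kind for their diagrammatic $(\infty,n)$-categories. Paoli \cite{pao} modelled connected $n$-types by semi-strict Tamsamani $n$-groupoids. Griffiths \cite{gri} studies weak units and weak interchange for globular operads in dimensions up to 4. In the degenerate setting, Brun, Fiedorowicz and Vogt \cite{bfv} showed that a strict monoid structure interchanging strictly with little $d$-cubes amounts to an $E_{d+1}$-structure, and Cheng and Corner \cite{cc3} analyse three strictly interchanging monoidal structures on a category.

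In this work we answer the general question, in all dimensions and with no degeneracy hypothesis. We call composition along bounding $i$-cells \emph{direction $i$}. The top direction $n-1$ of an $n$-category is automatically strict, so only directions $0,\dots,n-2$ are at issue. A \emph{pattern} specifies which of them are strict and which pairs interchange strictly. An \emph{Eckmann--Hilton pair} in a pattern consists of two strict directions with strict interchange.

The idea of the construction is to give each weak direction a coordinate, so that the constituents of a composite cell occupy boxes in a cube. We then add directions one at a time. For a weak direction we record the interval of time during which each constituent acts. All earlier compositions can be performed separately at each time, so they interchange strictly with the new one. This plays the role of the vertical coordinate in \cite{cc1}. For a strict direction we forget the times and remember only the order of those constituents whose boxes overlap. The result is a heap in the sense of Viennot \cite{vie}. It plays the role of the slide cliques of \cite{cc1}, and in the degenerate case it is the description of $\mathcal{A}ss\otimes\cC_d$, due to Boardman and Vogt, that is used in \cite[4.1]{bfv}.

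The main difficulty comes when a strict direction lies above several weak ones. Strict interchange then forces many cells to commute, and all these equations must be realised coherently in the weak $n$-category we started with. We introduce \emph{boxed operads} to control this. They have a unique prime decomposition, which reduces the coherence problem to the contractibility of certain finite posets.

\subsubsection*{Main construction}

For each set $S$ of directions we construct a contractible globular operad $P_S$. In it the directions in $S$ are strict, and so is every interchange involving a direction outside $S$. For each weak $n$-category $C$ we construct a $P_S$-algebra equivalent to $C$.

\subsubsection*{Main theorem}

Let $2\le n\le\omega$. Every weak $n$-category is equivalent to one obeying a given pattern if and only if the pattern has no Eckmann--Hilton pair.

\bigskip

The maximal patterns with this property correspond to the non-empty subsets $S\subseteq\{0,\dots,n-2\}$. For $n=3$ they are the three cases above: $\{0,1\}$ leaves interchange weak, $\{1\}$ leaves horizontal composition weak, and $\{0\}$ leaves vertical composition weak. For $n=4$ there are seven.

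The weak $n$-categories we start from are presheaves of spaces on $\Theta$, as in \cite{rez}. The semi-strict ones we produce are fully algebraic, in the sense of Batanin and Leinster \cite{bat,lei}. An equivalence is a coherent weak functor from the latter to the former which is essentially surjective in every dimension. As in \cite{cc1}, the theorem concerns individual structures and not their totalities. A strict direction is always both associative and unital, so Simpson's proposal is not one of our patterns.

Section~\ref{patterns} defines patterns and proves that an Eckmann--Hilton pair is an obstruction. Section~\ref{prelim} collects background material, and Section~\ref{boxed} develops boxed operads. In Section~\ref{construction} we show how to add a weak or a strict direction, and we iterate. In Section~\ref{main} we adjoin coherence cells and prove the main theorem. Section~\ref{future} lists some questions that remain.

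\subsubsection*{How to read this paper quickly}

The essential points are:
\begin{enumerate}
\item Patterns and equivalences (Definitions~\ref{def-pattern} and~\ref{def-equiv}).
\item Boxed operads (Definition~\ref{def-boxed}).
\item Paths and heaps (Definitions~\ref{def-path} and~\ref{def-heap}), and coherence for heaps (Proposition~\ref{heap-free}).
\item Theorem~\ref{thm-main}.
\end{enumerate}

\subsubsection*{Terminology conventions}

A space is an $\infty$-groupoid, and limits and fibres of spaces are homotopy limits and fibres. Sets are regarded as discrete spaces. Composites of cells are written in diagrammatic order. Unless it is called globular, an operad is a coloured symmetric operad in sets.

\section{Patterns of strictness}\label{patterns}

We begin by making the question precise, and then settle its negative half.

\subsection{Segal $n$-categories}

Write $D_m$ for the $m$-globe and $\partial D_m$ for its boundary. Let $\Theta$ be the category of free strict $\omega$-categories on globular sums, that is, on globular pasting diagrams. We use the same letter $\theta$ for a globular sum and for the corresponding object of $\Theta$.

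A \emph{Segal $\omega$-category} is a presheaf of spaces $C$ on $\Theta$ satisfying the Segal condition: $C(\theta)$ is the limit of the spaces $C(D_m)$ over the cells of the globular sum $\theta$. These form an $\infty$-category $\wCat$, containing $\Theta$ as a full subcategory. For any globular set $G$ we write $C(G)$ for the analogous limit, the space of $G$-shaped diagrams in $C$. Given a parallel pair $(u,v)\in C(\partial D_m)$, we write $C[u,v]$ for the fibre of $C(D_m)\to C(\partial D_m)$. When $m=0$ there is a unique, empty, parallel pair, and this fibre is $C(D_0)$.

There is a functor $\Delta\times\Theta\to\Theta$ taking $([k],\theta)$ to the string $[k](\theta)$ of $k$ arrows, each having hom $\theta$. For objects $u,v$ of $C$, the hom $C(u,v)\in\wCat$ takes $\theta$ to the fibre of $C([1](\theta))\to C(D_0)^2$.

We call $C$ a \emph{Segal $n$-category} if the spaces $C[u,v]$ of $n$-cells are discrete and $C(D_n)\to C(D_m)$ is an equivalence for all $m>n$. Rezk's weak $n$-categories \cite{rez} are the ones that are also complete. An $n$-type, regarded as a constant presheaf, is a complete example. Our construction does not need completeness and our counterexamples are $n$-types, so the main theorem holds with or without that condition.

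\subsection{Semi-strict $n$-categories}

We use globular operads as in \cite{bat,lei}. An $m$-dimensional operation has as its arity a globular sum $\theta$ of dimension at most $m$. For $m>0$ it has source and target operations of arity $\partial\theta$, the $(m-1)$-dimensional boundary of $\theta$; this is $\theta$ itself if $\dim\theta<m$. The operad is \emph{contractible} if it has a 0-dimensional operation and, for all such $m$ and $\theta$, every parallel pair of operations of arity $\partial\theta$ bounds an operation of arity $\theta$.

A \emph{system of compositions} is a choice of identity operations $a\mapsto1_a$ and of binary composites $*_i$ on $m$-cells for all $i<m$, with the usual sources and targets. We write $1(a)$ for the iterated identity on $a$ in whatever dimension is needed.

\begin{definition}\label{def-pattern}
Let $2\le n\le\omega$. A \emph{pattern} $\cE=(S,R)$ in dimension $n$ consists of a set $S$ of directions and a set $R$ of pairs $i<j$ of directions. Here the directions are $0,\dots,n-2$, or all natural numbers if $n=\omega$. A globular operad \emph{satisfies} $\cE$ if it has a system of compositions for which the following are equalities of operations.
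\begin{itemize}
\item For $i\in S$, in all dimensions above $i$:
\[(a*_ib)*_ic=a*_i(b*_ic),\qquad 1(s_ia)*_ia=a=a*_i1(t_ia),\]
where $s_i$ and $t_i$ are the $i$-dimensional source and target.
\item For $(i,j)\in R$, in all dimensions above $j$:
\begin{gather*}
(a*_jb)*_i(c*_jd)=(a*_ic)*_j(b*_id),\\
1(u)*_i1(v)=1(u*_iv),\qquad 1(x)*_j1(x)=1(x),
\end{gather*}
where $u,v$ are $j$-cells and $x$ is an $i$-cell.
\end{itemize}
An \emph{$\cE$-strict $n$-category} is an $n$-dimensional algebra for a contractible globular operad satisfying $\cE$. An \emph{Eckmann--Hilton pair} is a pair $(i,j)\in R$ with $i,j\in S$.
\end{definition}

As in \cite{lei}, $X$ is $n$-dimensional if the source and target maps $X_{m+1}\to X_m$ are equal and bijective for $m\ge n$. Contractibility then makes parallel $n$-dimensional operations act equally. Hence all laws involving direction $n-1$ hold in $X$, and this is why patterns omit it.

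For a set $S$ of directions, we write $\cE_S$ for the pattern $(S,R)$ in which $R$ contains every pair having a member outside $S$.

\subsection{Equivalences}

For a globular operad $P$, let $\Theta_P$ be the category of free $P$-algebras on globular sums. There is a functor $\pi\colon\Theta_P\to\Theta$ which fixes globular maps and sends each operation to the strict composite of its arity. The nerve $X\mapsto NX$ identifies $P$-algebras with presheaves of sets on $\Theta_P$ satisfying the Segal condition \cite{ber}. Thus $P$-algebras and Segal $\omega$-categories both give presheaves of spaces on $\Theta_P$, and we compare them there.

\begin{definition}\label{def-equiv}
A \emph{weak functor} from a $P$-algebra $X$ to a Segal $\omega$-category $C$ is a map $\phi\colon NX\to\pi^*C$ of presheaves of spaces. It is an \emph{equivalence} if, for every $m\ge0$ and every $(u,v)\in X(\partial D_m)$, the map
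\[X[u,v]\longrightarrow\pi_0\,C[\phi u,\phi v]\]
is surjective.
\end{definition}

A weak functor preserves every operation of $P$, including the coherence cells, up to coherent homotopy. Between $n$-categories, surjectivity for $m=n+1$ is faithfulness on $n$-cells.

\subsection{The Eckmann--Hilton obstruction}

The next result is a form of the classical obstruction to strictification (see \cite{sim}).

\begin{proposition}\label{obstruction}
Suppose that $P$ satisfies a pattern with an Eckmann--Hilton pair $(i,j)$. Then no $P$-algebra is equivalent to the $(j+2)$-type $K$ of the sphere $S^{j+1}$.
\end{proposition}

\begin{proof}
We first isolate the strict part of $\Theta_P$. For a category $\cI$, form $\beta\cI$ by adjoining an object $d$ with exactly two maps $\sigma,\tau$ to each old object, where $f\sigma=\sigma$ and $f\tau=\tau$ for all old maps $f$. Put
\[\cJ=\beta^{j-i-1}\Delta,\qquad\cD=\beta^i(\Delta\times\cJ).\]
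To $[q]\in\cJ$ assign the globular sum of $q$ copies of $D_{j+1}$ along $D_j$. To the other objects of $\cJ$ assign $D_{j-1},\dots,D_{i+1}$, in the order they were adjoined. To $([p],y)\in\cD$ assign $p$ copies of the globular sum for $y$, glued along $D_i$, and to the other objects of $\cD$ assign $D_{i-1},\dots,D_0$.

In any $P$-algebra the diagrams of these shapes form a presheaf on $\cD$. The maps $\sigma,\tau$ act as sources and targets, and the two copies of $\Delta$ act by $*_i$, $*_j$ and identities; the relations required are those of Definition~\ref{def-pattern}. This is natural in the algebra, so it defines a functor $\cD\to\Theta_P$. The iterated identities on an object are preserved by all these maps, so they give a cocone on this functor with vertex $D_0$.

Suppose that $\phi\colon NX\to\pi^*K$ is an equivalence, and choose an object $x$ of $X$. Using the cocone, $\phi$ restricts to a map of pointed presheaves on $\cD$, with constant target. A pointed presheaf $F$ on $\beta\cI$ gives one on $\cI$, and a pointed simplicial object $F$ gives another, by the respective formulas
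\[y\mapsto\fib\big(F(y)\to F(d)^2\big),\qquad[p]\mapsto\fib\big(F_p\to F_0^{p+1}\big).\]
Apply the first operation $i$ times, the second in $p$, the first $j-i-1$ times, and the second in $q$. We obtain a map of bisimplicial spaces.

Its source is $(p,q)\mapsto A^{pq}$, where $A$ is the set of $(j+1)$-cells from $1(x)$ to itself. By the Eckmann--Hilton argument this is the double bar construction of a commutative monoid. Its realisation $B$ is a connected commutative monoid, and so has the weak homotopy type of a product of Eilenberg--Mac~Lane spaces \cite[Corollary~4K.7]{hat}. In particular, composition with the Hopf map $\eta$ gives the zero map $\pi_2B\to\pi_3B$.

For the target put $K'=\Omega^{j-1}K$. Before the last operation we have the \v{C}ech nerve $[p]\mapsto(\Omega K')^p$ of the base point of $K'$. The last operation takes the \v{C}ech nerve of the base point in each degree. Realising in $q$ therefore gives the base component of $(\Omega K')^p$, and realising in $p$ then gives the simply connected cover of $K'$.

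The map $A\to\pi_2B\to\pi_2K'=\pi_{j+1}K$ is surjective because $\phi$ is an equivalence. So composition with $\eta$ vanishes on $\pi_2K'$. But it takes the generator to $\Sigma^{j-1}\eta\in\pi_{j+2}S^{j+1}$, which is non-zero.
\end{proof}

\section{Preliminaries on operads and Segal spaces}\label{prelim}

The material in this section is standard, and we state it in the form we will use.

\subsection{Algebras in spaces}

We write $\omega\circ_e\omega'$ for substitution into the input $e$, and $O(G)$ for the free $O$-algebra on a coloured set $G$. Nullary operations are called constants.

Let $\Alg(O)$ be the $\infty$-category of presheaves of spaces on finitely generated free $O$-algebras that take finite coproducts to products. It is presented by the model category of simplicial $O$-algebras, whose weak equivalences and fibrations are those of the underlying simplicial sets; see \cite{berg} and \cite[Section~5.5.9]{htt}. The algebra $O(G)$ remains free in $\Alg(O)$. That is, $\Map_O(O(G),Y)\simeq Y^G$, where $Y^G$ denotes the product over $g\in G$ of the space of $Y$ having the colour of $g$.

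For an $O$-algebra $A$, the \emph{enveloping operad} $O_A$ is the operad whose algebras are the $O$-algebras under $A$. It is functorial in the pair $(O,A)$, and its constants are the elements of $A$. If $A=O(G)$, its operations are the operations of $O$ with some inputs labelled by elements of $G$, up to renaming of the labelled inputs. In this case $A$ is cofibrant, so restriction gives an equivalence
\begin{equation}\label{envelope}
\Alg(O_A)\simeq\Alg(O)_{A/}.
\end{equation}
We write $\Alg(O;\wCat)$ for algebras in $\wCat$. These are the presheaves on $\Theta$ with values in $\Alg(O)$ that satisfy the Segal condition in each colour. Regarding $A$ as a constant presheaf, \eqref{envelope} holds for them too.

\subsection{Segal spaces}

For a simplicial space $Y$ and a simplicial set $L$, write $Y(L)=\Map(L,Y)$. If $Y$ satisfies the Segal condition, then $Y(-)$ takes inner anodyne maps to equivalences \cite[Section~3]{jt}. We need this for the following maps.

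\begin{lemma}\label{poset}
Let $E$ be a finite poset which is not an antichain. Let $L_E$ be the nerve of its lattice of down-sets, and let $\partial L_E$ consist of the chains that omit $\emptyset$ or omit $E$. Then $\partial L_E\to L_E$ is inner anodyne.
\end{lemma}

\begin{proof}
Let $L$ be the nerve of the poset of non-empty proper down-sets, so that $L_E=\Delta^0\star L\star\Delta^0$. The set $E_0$ of minimal elements is a vertex of $L$, and the inclusions $I\supseteq I\cap E_0\subseteq E_0$ contract $L$ to it. Thus $\{E_0\}\to L$ is anodyne.

Consider the monomorphisms $L'\to L''$ for which
\[(\Delta^0\star L'\star\Delta^0)\cup(\Delta^0\star L'')\cup(L''\star\Delta^0)\longrightarrow\Delta^0\star L''\star\Delta^0\]
is inner anodyne. They are closed under pushout, transfinite composition and retracts. For the horn $\Lambda^k_a\to\Delta^k$ the displayed map is the inner horn $\Lambda^{k+2}_{a+1}\to\Delta^{k+2}$. So they include all anodyne maps, and in particular $\{E_0\}\to L$. In that case the domain of the displayed map is obtained from $\partial L_E$ by filling one horn $\Lambda^2_1$.
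\end{proof}

For an operad $Q$, let $\Seg(Q)$ be the $\infty$-category of simplicial objects in $\Alg(Q)$ that satisfy the Segal condition. Constants $u,v$ of the same colour give points of $Y_0$, and we write $Y[u,v]$ for the fibre of $Y_1\to Y_0^2$ over them.

\section{Boxed operads}\label{boxed}

Once the cells of dimension less than $m$ are fixed, the ways of composing $m$-cells form an operad whose colours are the possible boundaries. This section describes the extra structure on that operad which we will carry from one dimension to the next.

\subsection{Boxes and cuts}

Fix $d\ge0$, which will be the number of weak directions added so far. A \emph{dyadic interval} is a subset of $[0,1)$ of the form $[k/2^r,(k+1)/2^r)$. A \emph{box} is a product of $d$ dyadic intervals. Two boxes that meet intersect in a box, and only finitely many boxes contain a given one. We identify any box $b$ with the whole cube by rescaling, and write $b\cdot c$ for the sub-box of $b$ corresponding to $c$. When $d=0$ there is just one box, a point.

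\begin{definition}\label{def-boxed}
A \emph{boxed operad} is an operad in which each input $e$ of each operation has a box $B_e$, and some inputs are declared \emph{clean}, subject to four axioms.
\begin{itemize}
\item[(B0)] The input of an identity is clean, and its box is the whole cube. In $\omega\circ_e\omega'$ the remaining inputs of $\omega$ keep their boxes, and stay clean if they were clean. An input $f$ of $\omega'$ acquires the box $B_e\cdot B_f$, and is clean if $e$ and $f$ both were. The box of a clean input is disjoint from the boxes of all other inputs.
\end{itemize}
Say that a box $b$ \emph{cuts} $\omega$ if $\omega=\omega'\circ_e\omega''$, where $e$ is clean and $B_e=b$.
\begin{itemize}
\item[(B1)] In this situation $\omega'$ and $\omega''$ are determined by $\omega$ and $b$. We write them as $\omega/b$ and $\omega|b$, and call $\omega|b$ the \emph{content} of $b$.
\item[(B2)] If $b$ and $c$ cut $\omega$ and are disjoint, then $c$ cuts $\omega/b$.
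\item[(B3)] If $b$ and $c$ cut $\omega$ and meet, then $b\cap c$ cuts $\omega|b$.
\end{itemize}
An operation is \emph{clean} if all its inputs are; in particular all constants are clean. A morphism of boxed operads is an operad map preserving boxes and clean inputs.
\end{definition}

In our examples a composite in a weak direction is clean, with its inputs in the two halves of the cube. A composite in a strict direction is not clean, because both inputs occupy the whole cube.

We will often use some immediate consequences of (B0) and (B1). Suppose that $b$ cuts $\omega$. Then each input box of $\omega$ lies inside $b$ or is disjoint from it, and $b$ still cuts after any substitution into the inputs of $\omega$. A box that cuts $\omega|b$, or that cuts $\omega/b$ and is disjoint from $b$, also cuts $\omega$ with the same content. Finally, a clean unary operation $w$ whose box is the whole cube is an identity, by (B1) applied to $w\circ\mathrm{id}=\mathrm{id}\circ w$.

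\begin{lemma}\label{cuts}
The following hold in a boxed operad.
\begin{enumerate}
\item If $b$ cuts $\omega$, then each clean input of $\omega$ is clean in whichever of $\omega/b$ and $\omega|b$ it belongs to.
\item If pairwise disjoint boxes $b_1,\dots,b_k$ cut $\omega$, then $\omega$ is obtained in a unique way by substituting into $k$ clean inputs having these boxes.
\item The clean operations form a boxed suboperad.
\end{enumerate}
\end{lemma}

\begin{proof}
An input $f$ is clean exactly when $B_f$ cuts with content the identity on $f$. If this holds in $\omega$, then $B_f$ cuts $\omega/b$ by (B2) or cuts $\omega|b$ by (B3), with the same content. This proves~(1).

For (2), cut along $b_1$. The other boxes cut $\omega/b_1$ by (B2), so we can continue. By (1) the inputs already created stay clean. Uniqueness follows by repeated use of (B1).

For (3), clean operations are closed under substitution by (B0), and both factors of a cut of a clean operation are clean by~(1).
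\end{proof}

\begin{remark}\label{three-boxes}
Part (2) requires more clean operations than binary composites provide. Write $I=[0,1)$, with halves $I_0$ and $I_1$. The boxes
\[I_0\times I_1\times I,\qquad I\times I_0\times I_1,\qquad I_1\times I\times I_0\]
are separated in pairs by bisections of the cube, but every bisection passes through one of them. Cells placed in these boxes must commute pairwise in any higher strict direction. The resulting hexagon of commutations will be coherent because there is a clean operation accepting all three cells at once.
\end{remark}

\subsection{Prime decomposition}

Consider expressions $\omega=w(\omega_1,\dots,\omega_k)$ in which $w$ is a clean $k$-ary operation and no $\omega_l$ is a constant. A non-constant operation is \emph{prime} if $w$ is an identity in every such expression for it. Identities are prime.

\begin{proposition}\label{primes}
Each operation of a boxed operad is uniquely of the form $w(p_1,\dots,p_k)$, with $w$ clean, $k\ge0$ and every $p_l$ prime, up to renaming the inputs of $w$.
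\end{proposition}

\begin{proof}
For constants we must have $k=0$. Otherwise there is at least one expression as above, and there are only finitely many possibilities for the boxes of $w$, since each contains an input box of $\omega$. Choose an expression with $k$ maximal and, subject to that, with the total volume of these boxes minimal. Then each $\omega_l$ is prime.

Now take two prime decompositions, and let $b$ be a box of the first. Intersect $b$ with the boxes of the second, keeping the intersections that contain an input box. They are pairwise disjoint, they cut $\omega|b$ by (B3), and together they contain all its input boxes. By Lemma~\ref{cuts}(2) they give an expression for the prime $\omega|b$. So there is only one of them, and it is $b$. By symmetry the two decompositions have the same boxes, and so they agree by Lemma~\ref{cuts}(2).
\end{proof}

Conversely, a decomposition of this kind can be used to define clean inputs.

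\begin{lemma}\label{converse}
Let $O$ be an operad whose inputs have boxes that compose as in (B0). Let $W$ be a suboperad with the same colours which is boxed, with all its operations clean. Suppose that each operation of $O$ is uniquely $w(p_1,\dots,p_k)$, where $w\in W$ and the $p_l$ belong to a given collection of non-constant operations that contains the identities and is closed under renaming inputs. Declare an input clean if it belongs to a $p_l$ that is an identity. Then $O$ is boxed, and its clean suboperad is $W$.
\end{lemma}

\begin{proof}
To decompose a substitution into $p_l$, we decompose the new $l$th factor and absorb its $W$-part into $w$. The other factors are unchanged, and (B0) follows.

Suppose that $\omega=\omega'\circ_e\omega''$ with $e$ clean, and let $w,w',w''$ be the respective $W$-parts. By uniqueness $w=w'\circ_ew''$, and the factors $p_l$ are distributed according to their boxes. Conversely each cut of $w$ gives a cut of $\omega$ in this way. So cuts of $\omega$ correspond bijectively to cuts of $w$, and (B1)--(B3) are inherited from $W$.
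\end{proof}

\subsection{Passing to the next dimension}\label{next}

Let $O$ be boxed and let $A=O(G)$ be free. Then $O_A$ is boxed: its inputs take their boxes and cleanness from $O$, and a cut of an operation is just a cut of the underlying operation of $O$. Any map of free algebras substitutes operations into the labelled inputs, so it preserves this structure by (B0). Thus the boxed operad $O_A$ is independent of the choice of $G$, and is functorial in $(O,A)$.

Now let $Q$ be any boxed operad. Define an operad $\Gr(Q)$ whose colours are the pairs $(u,v)$ of constants of $Q$ of the same colour. An operation with inputs of colours $(u_e,v_e)$ and output $(u,v)$ is an operation $\omega$ of $Q$ such that
\[\omega\big((u_e)_e\big)=u,\qquad\omega\big((v_e)_e\big)=v.\]
Its constants are the identities $1_u$, of colour $(u,u)$. A $\Gr(Q)$-algebra is a reflexive graph of $Q$-algebras whose vertices are the constants. Cuts in $\Gr(Q)$ are the same as cuts of the underlying operations, so $\Gr(Q)$ is boxed.

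\section{The main construction}\label{construction}

The operad $\Gr(Q)$ extends the existing compositions to cells of the next dimension. It remains to add composition in the new direction. Until Section~\ref{iterate}, $Q$ is a boxed operad with set of constants $A$. We write $V$ for the clean suboperad of $Q$, and $W=\Gr(V)$ for the clean suboperad of $\Gr(Q)$.

\subsection{Adding a weak direction}

\begin{definition}\label{def-path}
The operad $\Path(Q)$ has the colours of $\Gr(Q)$. An operation with inputs $e$ of colours $(u_e,v_e)$ and output $(u,v)$ consists of
\begin{itemize}
\item a dyadic interval $J_e$ for each input, and
\item for each $t\in[0,1)$, an operation $\omega_t$ of $Q$ with inputs $\{e\mid t\in J_e\}$.
\end{itemize}
We require $\omega_t$ to be independent of $t$ on each half-open interval into which the endpoints of the $J_e$ divide $[0,1)$. We also require, for all $t\in[0,1]$,
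\begin{equation}\label{matching}
\omega_{t^-}[\,v_e\mid J_e\text{ ends at }t\,]=\omega_t[\,u_e\mid J_e\text{ begins at }t\,].
\end{equation}
Here brackets denote substitution of constants, $\omega_{t^-}$ is the value just before $t$, and $\omega_{0^-}=u$ and $\omega_1=v$. To substitute one path into the input $e$ of another, rescale it to $J_e$ and substitute at each time in $J_e$.
\end{definition}

Substitution preserves \eqref{matching}, and the operad axioms hold because they hold at each time. Paths with every $J_e=[0,1)$ give a map $\Gr(Q)\to\Path(Q)$. There is also a binary operation $*$, which gives its two inputs the two halves of $[0,1)$ and has every $\omega_t$ an identity. For every operation $\omega$ of $Q$, including constants, we have
\begin{equation}\label{interchange}
\omega(x_1*y_1,\dots,x_k*y_k)=\omega(x_1,\dots,x_k)*\omega(y_1,\dots,y_k),
\end{equation}
since both sides are the path equal to $\omega$ on each half.

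By \eqref{matching}, the box $B_e$ of $e$ in $\omega_t$ is independent of $t\in J_e$. Give $e$ the box $B_e\times J_e$, and call it clean if it is clean in $\omega_t$ for all $t\in J_e$.

\begin{proposition}\label{path-boxed}
The operad $\Path(Q)$ is boxed, functorially in $Q$. The operation $*$ and the operations of $W$ are clean in it.
\end{proposition}

\begin{proof}
Only (B1)--(B3) need proof. We claim that $b\times J$ cuts a path $x=(\omega_t)$ if and only if
\begin{itemize}
\item $b$ cuts $\omega_t$ for all $t\in J$, and
\item every input box that meets $b\times J$ is contained in it.
\end{itemize}
These conditions are clearly necessary. Moreover the inner factor must be $(\omega_t|b)_{t\in J}$, and the outer factor must be $\omega_t/b$ on $J$ and $\omega_t$ elsewhere. This gives (B1).

For sufficiency we check that these two families are paths. At an interior point of $J$, the two sides of \eqref{matching} give two cuts of one operation along $b$, so their factors agree by (B1) for $Q$. At the start of $J$ all inputs of $\omega_t|b$ begin, by the second condition. Substituting their sources gives a constant, which we take as the source of the new input, and then \eqref{matching} holds for both families. The end of $J$ is similar.

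Suppose that $b\times J$ and $c\times J'$ both cut $x$. If they are disjoint, then $b$ and $c$ are disjoint whenever $J\cap J'$ is non-empty, so (B2) follows from the claim and (B2) for $Q$. If they meet, then $b\cap c$ cuts $\omega_t|b$ for $t\in J\cap J'$, and an input box meeting their intersection lies in both. So (B3) also follows from the claim.
\end{proof}

Next we make paths act on the morphisms of a Segal object. Indexing strings by finite subsets of an interval is a device familiar from Drinfeld's description of geometric realisation \cite{dri}.

\begin{proposition}\label{path-acts}
There is a functor $\Seg(Q)\to\Alg(\Path(Q))$, natural in $Q$, whose underlying family of spaces is naturally equivalent to $(Y[u,v])_{u,v}$.
\end{proposition}

\begin{proof}
We present $\Seg(Q)$ by Reedy fibrant Segal objects $Y$ in simplicial $Q$-algebras. For each $q$ there is a reflexive graph of simplicial $Q$-algebras
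\[Y(\Delta^1\times\Delta^q)\rightrightarrows Y(\Delta^q),\]
and each constant gives a vertex. For a finite set $T\subset[0,1)$, let $\Psi^T_q(u,v)$ be the simplicial set of strings of edges from $u$ to $v$ indexed by $T$. Let $\Psi_q(u,v)$ be the filtered colimit over $T$, where the transition maps insert identity edges.

An element of the colimit has an edge $y_t$ at every time $t$, and all but finitely many are identities. A path $(\omega_t)$ acts on strings $y^e$ by rescaling each $y^e$ to $J_e$ and forming the edges $\omega_t((y^e_t)_e)$. These form a string by \eqref{matching}. So $\Psi_q$ is a $\Path(Q)$-algebra, naturally in $q$. Let $\Psi$ be the diagonal of $\Psi_\bullet$. The construction commutes strictly with restriction along maps of operads.

It remains to show that $Y[u,v]=\Psi^{\{0\}}_0(u,v)\to\Psi(u,v)$ is a weak equivalence. A point of $\Psi_1^{\{0\}}(u,v)$ consists of two triangles sharing their long edge, each with one other edge degenerate. By the Segal condition each triangle is determined, up to contractible choice, by its long edge. The Segal condition in $q$ now shows that $\Psi^{\{0\}}_\bullet(u,v)$ is homotopy constant.

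Now let $T$ contain $0$ and have $k$ elements. The inclusion of the spine of $\Delta^k$ stays inner anodyne after taking the product with $\Delta^q$. So $\Psi^T_q(u,v)$ is equivalent to the fibre $\Phi^k_q$ of
\[Y(\Delta^k\times\Delta^q)\longrightarrow Y(\{0,k\}\times\Delta^q)\]
over $(u,v)$. The transition map from $\{0\}$ to $T$ is induced by the map $r\colon[k]\to[1]$ sending only $0$ to $0$. Let $\iota\colon[1]\to[k]$ include the endpoints. Then $r\iota=\mathrm{id}$, and $\mathrm{id}\le\iota r$ with equality at both endpoints. This inequality gives a simplicial homotopy from the identity of $\Phi^k_\bullet$ to $(\iota r)^*$. So the transition map is an equivalence on diagonals. The sets containing $0$ are cofinal, and the result follows.
\end{proof}

\subsection{Heaps}

For a strict direction we first consider only the clean operations. A \emph{rewrite} consists of a box $b$ and a colour $(u',v')$ of $\Gr(Q)$. It \emph{applies} to a constant $z\in A$ if $b$ cuts $z$ with content $u'$, and its result is then $(z/b)(v')$.

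Consecutive rewrites $(b_1,u_1,v_1)$ and $(b_2,u_2,v_2)$ with disjoint boxes can be exchanged. Indeed both boxes cut the intermediate constant, which is therefore $w(v_1,u_2)$ for some $w\in V$, by Lemma~\ref{cuts}(2). By (B1) the initial constant is $w(u_1,u_2)$, and either order takes it to $w(v_1,v_2)$.

\begin{definition}\label{def-heap}
The operad $H$ of \emph{heaps} has the colours of $\Gr(Q)$. An operation with inputs $e$ of colours $(u_e,v_e)$ and output $(u,v)$ consists of
\begin{itemize}
\item a box $B_e$ for each input, and
\item an ordering of the inputs in which the rewrites $(B_e,u_e,v_e)$ apply in succession, taking $u$ to $v$.
\end{itemize}
Orderings are identified if they differ by exchanges of adjacent inputs with disjoint boxes. To substitute a heap into $e$, replace $e$ by the inputs $f$ of that heap, in order, with boxes $B_e\cdot B_f$.
\end{definition}

The substituted rewrites apply, because a box cutting the content of $B_e$ cuts the whole constant. Substitution clearly respects exchanges and is associative and unital.

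The inputs of a heap form a poset, generated by putting $e<f$ when $e$ precedes $f$ and their boxes meet. The orderings representing the heap are the linear extensions of this poset. Inputs with equal boxes are comparable, so a heap has no non-trivial automorphisms.

Each operation of $W$ gives a heap with the same boxes. By Lemma~\ref{cuts}(2) this identifies $W$ with the suboperad of heaps whose boxes are pairwise disjoint. Let $*$ be the heap with two inputs, both occupying the whole cube. This operation is associative, and the empty heaps $1_u$ are its units. It satisfies \eqref{interchange} for all $\omega\in V$, since rewrites in different boxes of $\omega$ can be exchanged.

\begin{lemma}\label{heap-boxed}
Call an input of a heap clean if its box is disjoint from the boxes of all other inputs. Then $H$ is boxed, with clean suboperad $W$.
\end{lemma}

\begin{proof}
Axiom (B0) is clear. We claim that $b$ cuts a heap $x$ with source $u$ if and only if $b$ cuts $u$ and each input box lies inside $b$ or is disjoint from it. Necessity holds because a clean input can be moved to the front.

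For sufficiency, move the inputs inside $b$ to the front. By (B3) and (B1) for $Q$, a rewrite inside $b$ that applies to $(u/b)(z)$ also applies to $z$, and changes only $z$. So these inputs form a heap $x''$ with source $u|b$. Replacing them by a single clean input with box $b$ gives a heap $x'$, and $x$ is the result of substituting $x''$ into $x'$.

In any cut along $b$, the sources, boxes and orders of the two factors are forced to be these, which proves (B1). Axioms (B2) and (B3) follow from the claim and the same axioms for $u$.
\end{proof}

\subsection{Coherence for heaps}

An $H$-algebra $Z$ is a category with object set $A$ on which $V$ acts by functors. Its ordinary nerve $Z_\bullet$ is therefore a simplicial $V$-algebra. The next result says that imposing strict associativity and interchange on heaps loses no homotopical information. For a set $G$ coloured by pairs $(u,v)$, we write $Y^G$ for the product of the corresponding spaces $Y[u,v]$.

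\begin{proposition}\label{heap-free}
Let $Z=H(G)$ and $Y\in\Seg(V)$. Then evaluation at the generators is an equivalence
\[\Map_V(Z_\bullet,Y)\longrightarrow Y^G.\]
\end{proposition}

\begin{proof}
An element $x\in Z$ is a heap whose poset of inputs $E_x$ is labelled in $G$. The $k$-simplices of $Z_\bullet$ with composite $x$ correspond to chains of down-sets
\[\emptyset=I_0\subseteq I_1\subseteq\dots\subseteq I_k=E_x.\]
Here the $a$th factor is the heap on $I_a\setminus I_{a-1}$.

By Lemma~\ref{heap-boxed} and Proposition~\ref{primes}, $x$ is uniquely $w(p_1,\dots,p_l)$ with $w$ clean and the $p_a$ prime. Then $E_x$ is the disjoint union of the posets $E_{p_a}$, so a chain for $x$ is the same as a chain for each $p_a$. Hence $Z_k$ is the free $V$-algebra on the $k$-simplices with prime composite.

Let $Z^{(r)}_\bullet$ be the simplicial subalgebra generated by the simplices whose composite has at most $r$ inputs. Then $Z^{(0)}_\bullet$ is constant at $A$, and so is initial. For each prime $x$ with $r$ inputs, taking sub-heaps gives a map $L_{E_x}\to Z^{(r)}_\bullet$, in the notation of Lemma~\ref{poset}. It sends $\partial L_{E_x}$ into $Z^{(r-1)}_\bullet$. As $x$ varies, the remaining simplices are exactly the new free generators, in each degree. So $Z^{(r)}_\bullet$ is obtained from $Z^{(r-1)}_\bullet$ by pushout along the coproduct of the maps
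\[V(\partial L_{E_x})\longrightarrow V(L_{E_x}).\]
In each degree this adjoins free generators to a free algebra, so it is also a homotopy pushout.

A heap with one input is clean, so it is prime only if it is an identity operation. Thus the primes with $r=1$ are the generators. Each attaches an edge along its endpoints, and so $\Map_V(Z^{(1)}_\bullet,Y)\simeq Y^G$.

If $r\ge2$ then $E_x$ is not an antichain, since otherwise $x$ would be clean and not prime. By Lemma~\ref{poset}, the attachment does not change the space of maps to $Y$. Taking the limit over $r$ completes the proof.
\end{proof}

\subsection{Adding a strict direction}

We now restore the other operations of $Q$, without asking them to interchange with the new composition. Define the pushout of operads with fixed colours
\[Q^{\mathrm s}=\Gr(Q)\amalg_WH.\]

\begin{proposition}\label{strict-step}
The operad $Q^{\mathrm s}$ is boxed, functorially in $Q$, with clean suboperad $W$. There is a functor $\Seg(Q)\to\Alg(Q^{\mathrm s})$, natural in $Q$, whose underlying family of spaces is naturally equivalent to $(Y[u,v])_{u,v}$.
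\end{proposition}

\begin{proof}
We first describe the free algebras. Let $\Pi$ and $\Pi'$ be the non-identity primes of $\Gr(Q)$ and of $H$. Consider finite trees of composable operations from $\Pi$ and $\Pi'$ in which adjacent vertices are of different kinds. Given a coloured set $G$, let $U$ and $U'$ be the sets of such trees with leaves labelled in $G$ and with root in $\Pi$ and in $\Pi'$ respectively. Thus $U=\Pi(G\sqcup U')$ and $U'=\Pi'(G\sqcup U)$. By Proposition~\ref{primes} we have identifications of $W$-algebras
\begin{equation}\label{three-ways}
Z:=W(G\sqcup U\sqcup U')=\Gr(Q)(G\sqcup U')=H(G\sqcup U).
\end{equation}
So $Z$ is a $Q^{\mathrm s}$-algebra.

For any $Q^{\mathrm s}$-algebra $B$, the set of maps $Z\to B$ is therefore
\begin{equation}\label{pullback}
B^{G\sqcup U'}\times_{B^{G\sqcup U\sqcup U'}}B^{G\sqcup U}.
\end{equation}
An element assigns values to all generators and trees. It is subject to one equation for each tree, which expresses its value in terms of the values of its immediate subtrees. Induction on height identifies \eqref{pullback} with $B^G$. Hence $Z=Q^{\mathrm s}(G)$.

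Looking at elements that use each generator exactly once, we see that each operation of $Q^{\mathrm s}$ is uniquely an operation of $W$ applied to identities and alternating trees. None of these trees is a constant, since primes have inputs. Boxes extend to the pushout, because assigning boxes amounts to giving a map to the operad of all tuples of boxes. So Lemma~\ref{converse} makes $Q^{\mathrm s}$ boxed. A morphism of boxed operads preserves cuts, so it induces maps on $W$, $H$ and $Q^{\mathrm s}$. The last preserves clean inputs, since these are inputs of an outer operation from $W$.

Now let $Y\in\Seg(Q)$. Any $Q^{\mathrm s}$-algebra $Z$ in sets is a $Q$-algebra over $A\times A$, and hence over $Y_0\times Y_0$. Define
\[M(Z,Y)=\Map_Q(Z,Y_1)\times_{\Map_V(Z,Y_1)}\Map_V(Z_\bullet,Y),\]
where the spaces of maps into $Y_1$ are taken over $Y_0\times Y_0$.

When $Z=Q^{\mathrm s}(G)$, equation~\eqref{three-ways} shows that $Z$ is free over $Q$ on $G\sqcup U'$ and free over $V$ on $G\sqcup U\sqcup U'$. Together with Proposition~\ref{heap-free}, this identifies $M(Z,Y)$ with the homotopy pullback \eqref{pullback}, with $Y$ in place of $B$. By naturality in the generating set, the value computed for a tree again depends only on the values of its immediate subtrees. So, filtering by height, each tree contributes a point together with a path to a previously determined point. This is a contractible choice, and therefore $M(Z,Y)\simeq Y^G$.

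It follows that $M(-,Y)$ takes coproducts of finitely generated free algebras to products. It is thus an object of $\Alg(Q^{\mathrm s})$ with the required underlying spaces.

Finally, $M$ is a pullback of mapping spaces, so it is functorial under restriction along maps $f\colon Q\to\widetilde Q$. For $Y\in\Seg(\widetilde Q)$, the unit $Z\to f^*f_!Z$ gives maps $M(f_!Z,Y)\to M(Z,f^*Y)$, coherently in $f$. For $Z$ free on $G$ these are equivalences, because both sides are identified with $Y^G$ by evaluation at the generators. This is naturality in $Q$.
\end{proof}

\subsection{Iterating the construction}\label{iterate}

From now on we fix a set $S$ of natural numbers.

\begin{definition}
Let $O_0$ be the operad with one colour and only its identity operation, boxed with $d=0$. An \emph{$S$-computad} $X$ consists of a free $O_m$-algebra $X_m$ for each $m\ge0$, where, writing $Q_m=(O_m)_{X_m}$,
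\[O_{m+1}=\begin{cases}Q_m^{\mathrm s}&\text{if }m\in S,\\ \Path(Q_m)&\text{if }m\notin S.\end{cases}\]
A morphism is a sequence of algebra maps, each lying over the operad map induced by the earlier ones. It need not preserve generators. We write $\cA$ for the resulting category.
\end{definition}

The colours of $O_{m+1}$ are the parallel pairs in $X_m$, so $X$ is a globular set. A morphism out of $X$ is specified by choosing images for the generators, subject only to their boundaries. In particular each globular set $G$ generates a free $S$-computad $F^0G$.

The operation $*$ of $O_{i+1}$ is a composite $*_i$ of $(i+1)$-cells. The maps $O_m\to Q_m$ and $\Gr(Q_m)\to O_{m+1}$ extend it to all higher cells. The constants $1_u$ are the identities.

\begin{proposition}\label{laws}
Every $S$-computad satisfies the equations of $\cE_S$.
\end{proposition}

\begin{proof}
An equation between operations of $O_m$ persists in $O_{m+1}$, so it suffices to check each law in its lowest dimension. For $i\in S$, associativity and the unit laws hold for heaps.

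The three interchange equations for $i<j$ follow from the definition of $\Gr(Q_j)$ and from \eqref{interchange}, applied to $*_i$ and to constants. If $j\notin S$, then \eqref{interchange} holds for all operations. If $j\in S$ and $i\notin S$, then $*_i$ is clean in $O_{i+1}$, and it stays clean at every later step. So \eqref{interchange} holds for it in this case too.
\end{proof}

We now say what it means to interpret an $S$-computad in a Segal $\omega$-category. Let $\cC\in\Alg(Q_m;\wCat)$. For each $\theta$, the simplicial object $[k]\mapsto\cC([k](\theta))$ lies in $\Seg(Q_m)$. Apply Proposition~\ref{path-acts} or Proposition~\ref{strict-step} to it, functorially in $\theta$. This makes the homs $\cC(u,v)$ into an $O_{m+1}$-algebra in $\wCat$. By \eqref{envelope} we have obtained a functor
\begin{equation}\label{homs}
\Alg(O_m;\wCat)_{X_m/}\longrightarrow\Alg(O_{m+1};\wCat),
\end{equation}
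natural in $X\in\cA$.

\begin{definition}
An \emph{interpretation} of $X$ in $C$ is a sequence of $O_m$-algebra maps $\phi_m\colon X_m\to\cC_m$, where $\cC_0=C$ and $\cC_{m+1}$ is the image of $\phi_m$ under \eqref{homs}. We write $\Int^0(X,C)$ for the space of interpretations.
\end{definition}

More formally, the space of sequences of length $m$ maps to $\Alg(O_m;\wCat)$. Pulling back the left fibration $\Alg(O_m;\wCat)_{X_m/}$ gives the space of sequences of length $m+1$, and $\Int^0$ is the limit. All these maps are natural, so $\Int^0$ is a functor on $\cA^{\mathrm{op}}\times\wCat$.

\begin{proposition}\label{cellwise}
Well-order the generators of $X$ compatibly with dimension, and adjoin them one at a time. Then $\Int^0(X,C)$ is the limit of the resulting tower, and the step for an $m$-dimensional generator is a pullback of
\[C(D_m)\longrightarrow C(\partial D_m)\]
along the interpretation of its boundary. In particular $\Int^0(F^0G,C)\simeq C(G)$.
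\end{proposition}

\begin{proof}
Each $X_m$ is free, so giving $\phi_m$ amounts to giving an object of $\cC_m$ of the right colour for each generator. An interpretation of $F^0\partial D_m$ therefore consists of two objects of $C$, two objects of the hom between them, and so on. It is thus a point of $C(\partial D_m)$. Likewise $\Int^0(F^0D_m,C)\simeq C(D_m)$, compatibly with sources and targets.

A generator of $X$ and its boundary are classified by maps from $F^0D_m$ and $F^0\partial D_m$. Restricting along these gives the required square. It induces an equivalence on fibres, by the naturality of \eqref{homs}.
\end{proof}

\section{The main theorem}\label{main}

An $S$-computad obeys the strict laws that we want, but does not yet have coherence cells for the other laws. We adjoin these one dimension at a time, in the manner of \cite{che}, and extend the notion of interpretation as we go.

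\subsection{Coherence cells}

By induction on $k$ we define a category $\cA^k$ of $S$-computads with extra operations, free objects $F^kG$ on globular sets, and a set $P_k$ of $k$-dimensional operations. We start with $\cA^0=\cA$, and $P_0$ consists of the unique 0-cell of $F^0D_0$.

A \emph{symbol} of dimension $k\ge1$ is a triple $\kappa=(\theta,p^-,p^+)$, where $\dim\theta\le k$ and $p^-,p^+\in P_{k-1}$ are parallel operations of arity $\partial\theta$. The source and target inclusions $\partial\theta\to\theta$ make $p^-$ and $p^+$ into parallel cells of $F^{k-1}\theta$. An object of $\cA^k$ is an object $X$ of $\cA^{k-1}$ equipped with a $k$-cell
\[\kappa(y)\colon p^-(y)\to p^+(y)\]
for every such symbol and every globular map $y\colon\theta\to X$. Morphisms preserve these cells.

We build \emph{cellular} objects of $\cA^k$ by dimension. In dimension $m$ we first adjoin any set of generators, which we call \emph{basic}. Then, if $1\le m\le k$, we adjoin a new generator $\kappa(y)$ for each symbol $\kappa$ of dimension $m$ and each $y$ not yet treated, and repeat this countably many times. Arities are finite and have dimension at most $m$, so every $y$ is eventually treated. A morphism out of a cellular object is freely specified on its basic generators. Taking these to be the cells of $G$ gives $F^kG$.

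An element of $P_k$ of arity $\theta$ is a symbol $(\theta,p^-,p^+)$ together with any $k$-cell $p^-\to p^+$ of $F^k\theta$. This completes the induction. Using all symbols at once gives a category $\cA^\infty$, with cellular objects and free objects $FG$. The object $FG$ agrees with $F^kG$ up to dimension $k$.

\begin{proposition}\label{operad}
The sets $P_k$ form a contractible globular operad $P_S$ which satisfies $\cE_S$ and acts on every object of $\cA^\infty$.
\end{proposition}

\begin{proof}
The object $F\theta$ is the globular sum of the objects $FD_m$. So the $P_k$ are, by definition, the operations of Batanin's coendomorphism operad \cite{bat} of the coglobular object $FD_\bullet$. This operad acts on $\Hom(FD_\bullet,X)=X$. Applying each symbol to the universal diagram $\theta\to F\theta$ shows that it is contractible. The composites and identities of $S$-computads give a system of compositions. By Proposition~\ref{laws}, the two sides of each law of $\cE_S$ are equal, and so are their iterated sources and targets.
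\end{proof}

\begin{proposition}\label{interpret}
There is a functor $\Int$ from $(\cA^\infty)^{\mathrm{op}}\times\wCat$ to spaces with the following properties.
\begin{enumerate}
\item For cellular $X$, the space $\Int(X,C)$ is the limit of a tower indexed by the generators in order of construction. A basic $m$-dimensional generator contributes a pullback of $C(D_m)\to C(\partial D_m)$, and every other generator contributes an equivalence.
\item The presheaf $\theta\mapsto\Int(F\theta,C)$ on $\Theta_{P_S}$ is equivalent to $\pi^*C$.
\end{enumerate}
\end{proposition}

\begin{proof}
We construct functors $\Int^k$ for $\cA^k$ satisfying (1), beginning with Proposition~\ref{cellwise}. Suppose that $\Int^{k-1}$ has been constructed. By (1) we have $\Int^{k-1}(F^{k-1}\theta,C)\simeq C(\theta)$, naturally in $C$. By the Yoneda lemma, each cell $p$ of $F^{k-1}\theta$ determines a cell $\rho(p)$ of the strict $\omega$-category $\theta$, compatibly with sources, targets and globular maps.

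We claim that if $p\in P_m$ with $m<k$, then $\rho(p)$ is the composite of the whole arity of $p$. For $m=0$ this is clear. For $m\ge1$ the two cells are parallel by induction. But if $\dim\theta\le m$, then parallel $m$-cells of $\theta\in\Theta$ are equal. Indeed for $m=1$ the category $\theta$ is a linear order, and in general its non-empty homs are products of objects of $\Theta$ of dimension at most $m-1$.

Now take $X\in\cA^k$ and $\phi\in\Int^{k-1}(X,C)$. Given a symbol $\kappa=(\theta,p^-,p^+)$ of dimension $k$ and a map $y\colon\theta\to X$, restriction along $F^{k-1}\theta\to X$ gives a point of $C(\theta)$. By the claim, the boundary of its composite in $C$ is $(\phi p^-(y),\phi p^+(y))$. This identification is canonical, because the natural maps $C(\theta)\to C(\partial D_k)$ form a discrete space, by the Yoneda lemma. We therefore have two points of
\[C[\phi p^-(y),\phi p^+(y)],\]
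namely this composite and $\phi\kappa(y)$.

Let $\Int^k(X,C)$ be the space of $\phi$ together with a path between these two points for every $\kappa$ and $y$. It is the pullback of a product of diagonals along a natural map, so it is functorial. Suppose that $X$ is cellular. Then $\kappa(y)$ is a generator, and the composite depends only on earlier data. So the image of $\kappa(y)$ and its path together form a contractible choice. This proves (1) for $\Int^k$, and hence for $\Int=\lim_k\Int^k$.

For (2), each map of free $P_S$-algebras on globular sums induces a map $F\theta'\to F\theta$, since $P_S$ acts naturally on $\cA^\infty$. By (1) and the Yoneda lemma, the resulting presheaf is $\rho^*C$ for a functor $\rho\colon\Theta_{P_S}\to\Theta$. This functor fixes globular maps and, by the claim, sends each operation to the composite of its arity. Hence $\rho=\pi$.
\end{proof}

\subsection{The equivalence}

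\begin{proposition}\label{omega-case}
For every Segal $\omega$-category $C$ there is a $P_S$-algebra $X$ with an equivalence $NX\to\pi^*C$.
\end{proposition}

\begin{proof}
We build a cellular object $X\in\cA^\infty$ and a point $\phi\in\Int(X,C)$ together, by induction on dimension. Suppose both are given below dimension $m$. For each $(u,v)\in X(\partial D_m)$ and each component of $C[\phi u,\phi v]$, adjoin a basic generator $u\to v$, and interpret it by a point of that component. Then adjoin the generators $\kappa(y)$. Proposition~\ref{interpret}(1) says that $\phi$ extends as required.

Restricting $\phi$ along morphisms $F\theta\to X$ gives a map of presheaves on $\Theta_{P_S}$,
\[NX(\theta)=\Hom(F\theta,X)\longrightarrow\Int(F\theta,C)\simeq\pi^*C(\theta).\]
By the choice of basic generators it is an equivalence.
\end{proof}

\begin{proposition}\label{finite-case}
If $C$ is a Segal $n$-category with $n$ finite, then the algebra can be chosen to be $n$-dimensional.
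\end{proposition}

\begin{proof}
Take $X$ and $\phi$ as in the last proof. Let $\theta_{<n}$ be the globular subset of $\theta$ consisting of the cells of dimension less than $n$. The map $F\theta_{<n}\to F\theta$ is bijective below dimension $n$, so each morphism $F\theta'\to F\theta$ restricts uniquely to a morphism $F\theta'_{<n}\to F\theta_{<n}$. We can therefore define a presheaf on $\Theta_{P_S}$ by
\[\overline X(\theta)=\Hom(F\theta_{<n},X)\times_{\Int(F\theta_{<n},C)}\Int(F\theta,C).\]
All three terms satisfy the Segal condition, so $\overline X$ does too.

For $m<n$ we have $\overline X(D_m)=X_m$. The space $\overline X(D_n)$ is the disjoint union of the discrete spaces $C[\phi u,\phi v]$, over parallel pairs of $(n-1)$-cells of $X$. For $m>n$ we have $\overline X(D_m)\simeq\overline X(D_n)$, since the same holds for $C$. Hence $\overline X$ takes values in sets, and is the nerve of an $n$-dimensional $P_S$-algebra. Its projection to $\pi^*C$ agrees with $\phi$ below dimension $n$. From dimension $n$ upwards it induces equivalences on spaces of cells with given boundary.
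\end{proof}

We can now assemble the two halves.

\begin{theorem}[Main Theorem]\label{thm-main}
Let $2\le n\le\omega$, and let $\cE$ be a pattern in dimension $n$. The following are equivalent.
\begin{enumerate}
\item Every Segal $n$-category is equivalent to an $\cE$-strict $n$-category.
\item Every $n$-type is equivalent to an $\cE$-strict $n$-category.
\item The pattern $\cE$ has no Eckmann--Hilton pair.
\end{enumerate}
When they hold, a single contractible globular operad serves for all Segal $n$-categories.
\end{theorem}

\begin{proof}
Clearly (1) implies (2). An Eckmann--Hilton pair $(i,j)$ has $j+2\le n$, so (2) implies (3) by Proposition~\ref{obstruction}. If $\cE=(S,R)$ has no such pair, then all its laws are among those of $\cE_S$. So $P_S$ satisfies $\cE$ by Proposition~\ref{operad}, and (1) follows from Propositions~\ref{omega-case} and~\ref{finite-case}.
\end{proof}

\begin{corollary}
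The maximal patterns satisfying these conditions are the $\cE_S$ with $S$ non-empty. For finite $n$ there are exactly $2^{n-1}-1$ of them.
\end{corollary}

\begin{proof}
Every such pattern is contained in some $\cE_S$. An inclusion $\cE_S\subseteq\cE_{S'}$ means that $S\subseteq S'$ and that every pair in $S'$ already lies in $S$. For $S\ne S'$ this happens exactly when $S$ is empty and $S'$ is a singleton.
\end{proof}

\begin{remark}
Take $n=3$ and $S=\{0\}$. The homs of a 3-dimensional $P_S$-algebra are bicategories, and $*_0$ is strictly associative and unital. Both $*_0$ and its units preserve $*_1$ and identities, by the laws of $\cE_S$. They also preserve $*_2$ and the constraint cells, because parallel 3-dimensional operations act equally. So the algebra is a $\bicats$-category in the sense of \cite{cc1}. Thus weak vertical composition suffices for all weak 3-categories, without the assumption of double degeneracy.
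\end{remark}

\section{Future work}\label{future}

We have treated associativity and units together in each direction. Separating them gives a finer family of patterns, which includes Simpson's proposal. The result of Joyal and Kock \cite{jk} shows that two strictly associative directions can interchange strictly and still produce braidings. So a classification of the finer patterns would need a different criterion.

A second question concerns totalities. Cheng and Corner \cite{cc2} extend their comparison to functors and transformations, and one would like to do the same for each $P_S$. This requires a homotopy theory of all $P_S$-algebras, which we have not developed. Proposition~\ref{interpret} supplies one ingredient, by describing the whole space of interpretations of a cellular object.

\begin{thebibliography}{99}

\bibitem{bat} M.~A. Batanin. Monoidal globular categories as a natural environment for the theory of weak $n$-categories. \emph{Adv. Math.} 136 (1998), 39--103.

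\bibitem{ber} C.~Berger. A cellular nerve for higher categories. \emph{Adv. Math.} 169 (2002), 118--175.

\bibitem{berg} J.~E. Bergner. Rigidification of algebras over multi-sorted theories. \emph{Algebr. Geom. Topol.} 6 (2006), 1925--1955.

\bibitem{bfv} M.~Brun, Z.~Fiedorowicz and R.~M. Vogt. On the multiplicative structure of topological Hochschild homology. \emph{Algebr. Geom. Topol.} 7 (2007), 1633--1650.

\bibitem{ch} C.~Chanavat and A.~Hadzihasanovic. Semi-strictification of $(\infty,n)$-categories. arXiv:2507.00146.

\bibitem{che} E.~Cheng. Monad interleaving: a construction of the operad for Leinster's weak $\omega$-categories. arXiv:math/0309336.

\bibitem{cc1} E.~Cheng and A.~S. Corner. Weak vertical composition. arXiv:2212.11865.

\bibitem{cc2} E.~Cheng and A.~S. Corner. Weak vertical composition II: totalities. arXiv:2308.09806.

\bibitem{cc3} E.~Cheng and A.~S. Corner. A higher-order Eckmann--Hilton argument. arXiv:2606.12357.

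\bibitem{dri} V.~Drinfeld. On the notion of geometric realization. \emph{Mosc. Math. J.} 4 (2004), 619--626.

\bibitem{gps} R.~Gordon, A.~J. Power and R.~Street. Coherence for tricategories. \emph{Mem. Amer. Math. Soc.} 117 (1995), no.~558.

\bibitem{gri} R.~Griffiths. Higher categories and slices of globular operads. arXiv:2305.15229.

\bibitem{hat} A.~Hatcher. \emph{Algebraic Topology}. Cambridge University Press, 2002.

\bibitem{hen} S.~Henry. Regular polygraphs and the Simpson conjecture. arXiv:1807.02627.

\bibitem{jk} A.~Joyal and J.~Kock. Weak units and homotopy 3-types. \emph{Contemp. Math.} 431 (2007), 257--276.

\bibitem{jt} A.~Joyal and M.~Tierney. Quasi-categories vs Segal spaces. \emph{Contemp. Math.} 431 (2007), 277--326.

\bibitem{lei} T.~Leinster. \emph{Higher Operads, Higher Categories}. Cambridge University Press, 2004.

\bibitem{htt} J.~Lurie. \emph{Higher Topos Theory}. Princeton University Press, 2009.

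\bibitem{pao} S.~Paoli. Semistrict Tamsamani $n$-groupoids and connected $n$-types. arXiv:math/0701655.

\bibitem{rez} C.~Rezk. A cartesian presentation of weak $n$-categories. \emph{Geom. Topol.} 14 (2010), 521--571.

\bibitem{sim} C.~Simpson. Homotopy types of strict 3-groupoids. arXiv:math/9810059.

\bibitem{vie} G.~X. Viennot. Heaps of pieces, I: basic definitions and combinatorial lemmas. \emph{Lecture Notes in Math.} 1234 (1986), 321--350.

\end{thebibliography}

\end{document}
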